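\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Conf}{Conf}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Mixed Tate Representations of Maximal Pro-$p$ Galois Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any field containing a primitive $p$th root of unity. We prove that
the maximal pro-$p$ extension of $F$ is cut out by mixed Tate representations
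over $\Z_p$. In particular, if $F$ contains all $p$-power roots of unity, its
maximal pro-$p$ Galois group is residually torsion-free nilpotent. We also prove
that, for each $d$, the complement of the closed points of degree at most $d$ in
the affine line over $F$ is a pro-$p$ $K(\pi,1)$. The main step realizes a cyclic
extension of $F$ as the fixed locus of a linear automorphism, and applies Smith
theory to the complement of all $F$-rational hyperplanes.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a field $F$ containing a primitive $p$th root of unity. Write
$G_F$ for its absolute Galois group, $F(p)$ for its maximal pro-$p$ extension,
and $G_F(p)$ for $\Gal(F(p)/F)$. A \emph{mixed Tate lattice} is a free
$\Z_p$-module of finite rank with a continuous action of $G_F$ and a stable flag
whose successive quotients have the form $\Z_p(j)$. The cyclotomic character is
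trivial mod $p$, so such an action factors through $G_F(p)$.

By Kummer theory, each cyclic extension of $F$ of degree $p$ lies in the field
cut out by a mixed Tate lattice of rank two. Does every finite Galois
$p$-extension lie in the field cut out by a mixed Tate lattice? One cannot simply
embed its Galois group in a unitriangular group over $\Fp$ and lift, as mod $p$
Galois representations need not lift even to $\Z/p^2$ \cite{MS}, \cite{Fl}. Nor
can one induce Kummer representations from a finite extension, as this introduces
permutation representations among the composition factors.

We show that the answer is yes for every $F$ and $p$ (Theorem \ref{main}). Every
finite $G_F(p)$-module of $p$-power order therefore embeds in the reduction of a
mixed Tate lattice. When the cyclotomic character is trivial, $G_F(p)$ is an
inverse limit of torsion-free nilpotent $p$-adic Lie groups. As an application,
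we express $G_{F(t)}(p)$ as an inverse limit of successive extensions of $G_F(p)$
by free pro-$p$ groups, in which each stage computes the cohomology of the
corresponding punctured line (Theorem \ref{lines}).

When $G_F(p)$ is finitely generated, its structure has been determined by
Pstr\k{a}gowski \cite{Ps}. That theorem is far more precise than ours, but does
not apply to global fields or function fields. The lattices we use are the
modules of paths on punctured lines studied by Deligne \cite{D} and Wojtkowiak
\cite{W}; their matrix coefficients are the \'etale multiple polylogarithms. For
a fixed set of algebraic punctures, the field cut out by the outer Galois action
was described by Anderson and Ihara \cite{AI}. Goncharov conjectured that
multiple polylogarithms generate all rational mixed Tate motives over a field
\cite[Conj.~17]{G}, and Kupers, Rudenko and Sierra proved this for number fields
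\cite{KRS}. The question treated here is an integral one, and our theorem does
not prove Goncharov's conjecture; see Section \ref{weights}.

Here is the idea of the proof. Suppose that $z\in G_F$ fixes all paths on
punctured lines whose punctures and end points lie in $F$. It is enough to show
that $z$ has the same property over each cyclic extension $E=F(\theta)$ of degree
$p$, where $\theta^p\in F$. Multiplication by $\theta$ induces an automorphism of
order $p$ of the projective space dual to the $F$-vector space $E$, and its fixed
locus is $\Spec E$. The failure of $z$ to fix paths ending at a fixed point is
measured by a loop invariant under this automorphism. Once all $F$-rational
hyperplanes are removed, the universal pro-$p$ covering is acyclic, and Smith
theory forces the loop to be trivial. It is important to remove all of them:
stable arrangements and arrangements of fiber type are each cofinal, so we never
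need an arrangement that is both.

\medskip
\noindent{\sl Conventions.} All fields contain a primitive $p$th root of unity,
which we use to identify $\mu_p$ with $\Fp$. We write $F_s$ for a separable
closure of $F$, and $\overline X=X\otimes_F F_s$. Cohomology is \'etale or
continuous, with coefficients $\Fp$ unless others are shown. We use freely that
it takes cofiltered limits of affine schemes to colimits \cite[VII]{SGA4}. Paths
are composed from right to left.

\section{Pro-$p$ $K(\pi,1)$ Schemes}

A \emph{$p$-covering} of a connected affine scheme $X$ is a finite \'etale
covering whose monodromy group is a $p$-group. Write $\pi(X,x)$, or $\pi(X)$, for
the maximal pro-$p$ quotient of $\pi_1(X,x)$. Write $\widetilde X$ for the limit
of the pointed connected Galois $p$-coverings. A $p$-covering of a $p$-covering
is a $p$-covering, so $H^1(\widetilde X)=0$.

\begin{definition}
The scheme $X$ is a \emph{pro-$p$ $K(\pi,1)$} if $H^i(\widetilde X)=0$ for all
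$i>0$.
\end{definition}

In this case the Hochschild--Serre spectral sequence gives
$H^\bullet(\pi(X),M)\cong H^\bullet(X,M)$ for each $\pi(X)$-module $M$ of finite
$p$-power order.

\begin{lemma}\label{criterion}
Let $K$ be a closed normal subgroup of $\pi(X)$, and let $Y=\widetilde X/K$. If
$H^i(Y)=0$ for all $i\ge2$, then $X$ is a pro-$p$ $K(\pi,1)$, and $K=\pi(Y)$ is a
free pro-$p$ group.
\end{lemma}

\begin{proof}
If $f:Y'\to Y$ is a $p$-covering, then $f_*\Fp$ is an iterated extension of
constant sheaves. So $H^i(Y')=0$ for $i\ge2$. The same holds for $\widetilde X$,
which is a limit of such coverings. Thus $\widetilde X$ is acyclic, and
$H^2(K)=H^2(Y)=0$. A pro-$p$ group with vanishing $H^2$ is free
\cite[I.4.2]{Se}.
\end{proof}

The next result is a simple case of the fibration arguments of Friedlander
\cite{Fr}.

\begin{proposition}\label{fibration}
Let $B$ be a connected noetherian affine scheme over a field, and suppose that it
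is a pro-$p$ $K(\pi,1)$. Let $h_1,\dots,h_r$ be regular functions on $B$ with
$h_i-h_j$ invertible for $i\ne j$. Set
$$
X=B\times\A^1-\bigcup_j\{t=h_j\}.
$$
Then $X$ is a pro-$p$ $K(\pi,1)$. For each geometric fiber $X_b$, the group
$\pi(X_b)$ is free of rank $r$ and injects into $\pi(X)$.
\end{proposition}

\begin{proof}
Let $B'\to B$ be finite \'etale. By homotopy invariance and the Gysin sequence
\cite[XV, XVI]{SGA4}, $H^\bullet(X\times_BB')$ is a free $H^\bullet(B')$-module
on $1$ and the Kummer classes of the $t-h_j$. Passing to the limit, we find that
$Y=X\times_B\widetilde B$ is connected, that these classes form a basis of
$H^1(Y)$, and that $H^i(Y)=0$ for $i\ge2$. By (\ref{criterion}), $X$ is a pro-$p$
$K(\pi,1)$, and $\pi(Y)$ is a free subgroup of $\pi(X)$ of rank $r$.

The same argument over a geometric point shows that $\pi(X_b)$ is free of rank
$r$. The fiber lifts to $Y$, and $\pi(X_b)\to\pi(Y)$ induces an isomorphism on
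$H^1$. It is therefore a surjection between free pro-$p$ groups of the same
finite rank, and hence an isomorphism.
\end{proof}

\section{Complements of Rational Hyperplanes}

A \emph{linear complement over $F$} is the complement in some $\A^n_F$ of
finitely many affine hyperplanes, each defined over $F$. We declare $\A^0$ to be
of \emph{fiber type}. For $n>0$, a linear complement is of fiber type if it is
obtained as in (\ref{fibration}) from a linear complement $B\subseteq\A^{n-1}$ of
fiber type and affine linear functions $h_j$. An example is
$$
\Conf_n=\{(t_1,\dots,t_n)\in\A^n: t_i\ne t_j\text{ for }i\ne j\}.
$$
By (\ref{fibration}), $\overline U$ is a pro-$p$ $K(\pi,1)$ whenever $U$ is of
fiber type. The notion is due to Falk and Randell \cite{FR}. The following way of
enlarging an arrangement is used by Hain \cite[\S3]{H} to produce rational
$K(\pi,1)$ spaces.

\begin{proposition}\label{cofinal}
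Every linear complement over $F$ can be made of fiber type by removing finitely
many further hyperplanes defined over $F$.
\end{proposition}

\begin{proof}
Each of the given hyperplanes in $\A^n$ is either pulled back from $\A^{n-1}$ or
is the graph of an affine linear function $h_j$ on $\A^{n-1}$. Remove from
$\A^{n-1}$ the hyperplanes of the first kind and the zero loci of the $h_i-h_j$,
$i\neq j$. By induction, what remains contains a linear complement $B$ of fiber
type. Now remove the graphs from $B\times\A^1$.
\end{proof}

\section{Paths on Punctured Lines}

Let $X$ be a geometrically connected affine variety over $F$, and let
$a,b\in X(F_s)$. Write $P(X;a,b)$ for the profinite set of \emph{paths} from $a$
to $b$. These are the isomorphisms between the fiber functors at $a$ and $b$ on
the $p$-coverings of $\overline X$. They form a torsor under
$\pi(\overline X,a)$. Each $z\in G_F$ induces bijections
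$P(X;a,b)\to P(X;za,zb)$, which are compatible with composition of paths and with
$F$-morphisms.

Now let $S\subset F$ be finite, let $X=\A^1-S$, and let $a,b\in F-S$. Denote the
augmentation ideal of $\Z_p[[\pi(\overline X,a)]]$ by $I$, and set
$M=\Z_p[[P(X;a,b)]]$. We call the $G_F$-modules $M/MI^n$ \emph{path lattices}.

\begin{proposition}\label{tate}
Path lattices are mixed Tate lattices. An element of $G_F$ acts trivially on
$P(X;a,b)$ if and only if it acts trivially on $M/MI^n$ for all $n$.
\end{proposition}

\begin{proof}
The group $\pi=\pi(\overline X,a)$ is free, so $\Z_p[[\pi]]$ is a ring of
noncommutative power series \cite[I.1.5]{Se}. Hence $\bigcap I^n=0$, which gives
the second assertion, and $I^j/I^{j+1}\cong(\pi^{\mathrm{ab}})^{\otimes j}$. The
punctures are rational, so Kummer theory gives
$\pi^{\mathrm{ab}}\cong\Z_p(1)^S$. Left multiplication by a path $\gamma$ is an
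isomorphism $I^j/I^{j+1}\to MI^j/MI^{j+1}$. It does not depend on $\gamma$, and
is therefore equivariant.
\end{proof}

\begin{lemma}\label{family}
Let $B$, $h_j$ and $X$ be as in {\rm(\ref{fibration})}, and let $a,b$ be sections
of $X\to B$. Let $\kappa$ be a field and $\Spec\kappa\to B$ a morphism. Then the
kernel of $G_\kappa\to\pi(B)$ acts trivially on $P(X_\kappa;a,b)$.
\end{lemma}

\begin{proof}
A path $\gamma\in P(X_\kappa;a,b)$ determines an isomorphism $[\gamma]$ of fiber
functors on the $p$-coverings of $X$. By (\ref{fibration}), the map
$\gamma\mapsto[\gamma]$ is injective. If $z\in G_\kappa$ has image $\bar z$ in
$\pi(B)$, then $[z\gamma]=b_*(\bar z)\,[\gamma]\,a_*(\bar z)^{-1}$.
\end{proof}

\begin{definition}
Let $Z_F$ be the group of all $z\in G_F$ that act trivially on $P(\A^1-S;a,b)$
for every finite $S\subset F$ and all $a,b\in F-S$.
\end{definition}

\begin{lemma}\label{linear}
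Suppose that $F$ is infinite. If $U$ is a linear complement over $F$ and
$a,b\in U(F)$, then $Z_F$ acts trivially on $P(U;a,b)$.
\end{lemma}

\begin{proof}
An $F$-rational line through $a$ meets $U$ in a curve of the form $\A^1-S$ with
$S\subset F$. A line through $a$ and $b$ thus supplies one fixed path. It remains
to show that $Z_F$ acts trivially on $\pi(\overline U,a)$.

As $F$ is infinite, some $F$-rational line $\ell$ through $a$ meets all the
removed hyperplanes, and meets them in distinct points. The Kummer classes of
their equations form a basis of $H^1(\overline U)$, so restriction to
$H^1(\overline{\ell\cap U})$ is injective. Hence
$\pi(\overline{\ell\cap U},a)\to\pi(\overline U,a)$ is surjective.
\end{proof}

\section{The Main Theorem}

\begin{theorem}\label{main}
Let $F$ be a field containing a primitive $p$th root of unity.
\begin{enumerate}
\item[(a)] Each finite Galois $p$-extension of $F$ is contained in the field cut
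out by a mixed Tate lattice. The lattice can be taken to be a finite direct sum
of path lattices.
\item[(b)] Each finite $\Z/p^m$-module with a continuous action of $G_F(p)$
embeds equivariantly in $L/p^mL$ for some mixed Tate lattice $L$.
\end{enumerate}
\end{theorem}

This rests on the following result, whose proof is postponed to Section
\ref{smith}.

\begin{theorem}\label{ascent}
If $F$ is infinite and $E/F$ is cyclic of degree $p$, then $Z_F\subseteq Z_E$. In
particular, $Z_F\subseteq G_E$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E/F$ be a finite Galois $p$-extension. It is a tower of cyclic extensions of
degree $p$. So if $F$ is infinite, (\ref{ascent}) gives $Z_F\subseteq G_E$. If
$F$ is finite, the same inclusion holds because $F(p)=F(\mu_{p^\infty})$ and
$Z_F$ acts trivially on $P(\A^1-\{0\};1,1)=\Z_p(1)$.

By (\ref{tate}), $Z_F$ is the intersection of the kernels of the path lattices.
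These kernels are closed, and $G_F-G_E$ is compact. So finitely many of them have
intersection contained in $G_E$. This proves (a).

Let $N$ be a module as in (b). By (a), the action on $N$ factors through the
image $\Gamma\subset GL_n(\Z_p)$ of $G_F$ acting on some mixed Tate lattice
$L_0$. Choose an injective additive map $\lambda:N\to(\Z/p^m)^r$. Then
$v\mapsto(\gamma\mapsto\lambda(\gamma v))$ embeds $N$ in $C(\Gamma,\Z/p^m)^r$,
where $\Gamma$ acts on continuous functions by right translation.

Let $V_k\subseteq C(\Gamma,\Q_p)$ consist of the polynomials of degree at most
$k$ in the matrix entries, and set $L_k=V_k\cap C(\Gamma,\Z_p)$ for $k\ge1$. The
representation $V_k$ is a quotient of a finite sum of tensor powers of
$L_0\otimes\Q_p$. It therefore has a stable flag with quotients $\Q_p(j)$.
Intersecting this flag with the lattice $L_k$ shows that $L_k$ is mixed Tate. By
construction, $L_k/p^mL_k$ injects into $C(\Gamma,\Z/p^m)$.

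Each continuous function $\Gamma\to\Z/p^m$ extends continuously to
$\Z_p^{\,n^2}$. By Mahler's theorem, the extension is the reduction of a
$\Z_p$-valued polynomial. So $C(\Gamma,\Z/p^m)$ is the increasing union of the
$L_k/p^mL_k$, and we may take $L=L_k^{\oplus r}$ with $k$ large.
\end{proof}

\begin{corollary}\label{nilpotent}
If $F$ contains all $p$-power roots of unity, then $G_F(p)$ is an inverse limit
of closed subgroups of unitriangular groups over $\Z_p$. In particular, it is
residually torsion-free nilpotent, and it injects into the group of
$\Q_p$-points of its continuous prounipotent completion.
\end{corollary}

\begin{proof}
Here $\Z_p(1)$ is trivial, so $G_F$ acts on each mixed Tate lattice by
unitriangular matrices. Apply (\ref{main})(a).
\end{proof}

For function fields over $\C$, this has a topological form.

\begin{corollary}
Let $X$ be a smooth connected complex variety, and let $Q$ be a finite nilpotent
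quotient of $\pi_1(X(\C))$. There is a nonempty Zariski open subset $U$ such that
$\pi_1(U(\C))\to Q$ factors through a torsion-free nilpotent group.
\end{corollary}

\begin{proof}
Treating the Sylow subgroups separately, we may suppose that $Q$ is a $p$-group.
Put $F=\C(X)$. By (\ref{main}), $G_F\to Q$ factors through the unitriangular
image $\Gamma$ of $G_F$ on a finite sum of path lattices. Each summand is defined
by a finite subset $S\cup\{a,b\}$ of $F$, and so by a rational map from $X$ to
some $\Conf_n$. Choose $U$ on which all these maps are regular. By
(\ref{family}), with $B=\Conf_n$ over $\C$, the map $G_F\to\Gamma$ factors
through the \'etale fundamental group of $U$.
\end{proof}

\section{Removing Points of Bounded Degree}

For a set $S$ of closed points of $\A^1_F$, viewed as monic irreducible
polynomials, put $X_S=\Spec F[t][S^{-1}]$. Let $S_d$ be the set of all closed
points of degree at most $d$, and write $X_d$ for $X_{S_d}$. Thus $X_0=\A^1_F$.

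In this section only, we use the norm residue theorem of Rost and Voevodsky
\cite{V}. It implies that the ring $H^\bullet(\Spec\kappa)$ is generated in
degree one for each of our fields $\kappa$. Since $H^1(\Spec\kappa(p))=0$, the
scheme $\Spec\kappa(p)$ is acyclic.

\begin{theorem}\label{lines}
Let $d\ge1$, and suppose that $S_{d-1}\subseteq S\subseteq S_d$.
\begin{enumerate}
\item[(a)] For each closed point of degree $d$, with residue field $\kappa$, the
homomorphism $G_\kappa(p)\to\pi(X_{d-1})$ is injective.
\item[(b)] The scheme $X_S$ is a pro-$p$ $K(\pi,1)$.
\item[(c)] The kernel of the surjection $\pi(X_S)\to\pi(X_{d-1})$ is a free
pro-$p$ group.
\end{enumerate}
\end{theorem}

\begin{proof}
By homotopy invariance, $\A^1_{F(p)}$ is acyclic. So $X_0$ is a pro-$p$
$K(\pi,1)$ with group $G_F(p)$. By induction on $d$, we may assume that
$B=X_{d-1}$ is a pro-$p$ $K(\pi,1)$.

To prove (a), we represent elements of $\kappa$ by polynomials of degree less
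than $d$, as in Milnor's computation of the $K$-theory of $F(t)$
\cite[\S2]{Mi}. The difference of two distinct such polynomials is a unit on $B$.
So each finite set $T\subset\kappa$, together with points $a,b\in\kappa-T$,
extends to a family over $B$ of the kind considered in (\ref{family}). That lemma
shows that the kernel of $G_\kappa\to\pi(B)$ lies in $Z_\kappa$. By
(\ref{main})(a), $Z_\kappa$ has trivial image in $G_\kappa(p)$.

Next let $\Sigma$ be a finite set of points of degree $d$, and let
$\widetilde\Sigma$ be its inverse image in $\widetilde B$. By (a), the part of
$\widetilde\Sigma$ over a point with residue field $\kappa$ is the product of
$\Spec\kappa(p)$ with a profinite set. Thus $H^j(\widetilde\Sigma)=0$ for $j>0$.
The limit of the Gysin sequences of the $p$-coverings of $B$ is an exact sequence
$$
H^i(\widetilde B)\to H^i(\widetilde B-\widetilde\Sigma)\to
H^{i-1}(\widetilde\Sigma).
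$$
Its middle term therefore vanishes for $i\ge2$. Let $\Sigma$ run over the finite
subsets of $S-S_{d-1}$. We conclude that $Y=\widetilde B\times_BX_S$ has
$H^i(Y)=0$ for $i\ge2$. The scheme $Y$ is connected, being a localization of the
integral scheme $\widetilde B$. Now (b) and (c) follow from (\ref{criterion}).
\end{proof}

Since $G_{F(t)}(p)=\varprojlim\pi(X_d)$, this gives the description of
$G_{F(t)}(p)$ stated in the introduction.

\begin{remark}
Some hypothesis on $S$ is needed in (b). Suppose that $p$ is odd and that $S$ is
a single point of degree two, with equation $f$ and residue field $\kappa$. Then
$H_1(\overline{X}_S,\Fp)$ is the sum of the trivial character and a character of
order two. So the geometric fundamental group has procyclic image in $\pi(X_S)$,
and $f$ induces an isomorphism $\pi(X_S)\cong\pi(\A^1_F-\{0\})$. The classes
coming from $H^2(\pi(X_S))$ thus have residues in $F^\times/p$, whereas
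$H^2(X_S)$ maps onto $\kappa^\times/p$.
\end{remark}

\section{Proof of Theorem \ref{ascent}}\label{smith}

We need a form of Smith's fixed point theorem. For Smith theory in \'etale
cohomology see Symonds \cite{Sy}; its use on towers of coverings appears in the
work of P\'al \cite{Pal} on the real section conjecture.

\begin{lemma}\label{fixed}
Let $C$ be a cyclic group of order $p$. Let $(Y_\alpha)$ be a cofiltered system
of connected affine $F_s$-varieties of dimension $n$, with $C$-actions and
equivariant transition maps. Suppose that each $Y_\alpha^C$ is a finite set of
$F_s$-points, and that $\varinjlim H^i(Y_\alpha)=0$ for all $i>0$. Then
$\varprojlim Y_\alpha^C$ is a single point.
\end{lemma}

\begin{proof}
Let $Y=Y_\alpha$. Let $q:Y\to Y/C$ be the quotient map, and let $j$ be the
inclusion of $Y-Y^C$. Each stalk of $q_*j_!\Fp$ is a free $\Fp[C]$-module, of
rank $0$ or $1$. So the equivariant cohomology
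$$
H^i_C(Y,j_!\Fp)=H^i\big(Y/C,(q_*j_!\Fp)^C\big)
$$
vanishes for $i>2n$. For such $i$, restriction is therefore an isomorphism
$$
H^i_C(Y)\cong H^i_C(Y^C)=H^i(C)\otimes H^0(Y^C).
$$
Take the colimit over $\alpha$. By the spectral sequence
$H^a(C,H^b(Y_\alpha))\Rightarrow H^{a+b}_C(Y_\alpha)$, the left side becomes the
one dimensional space $H^i(C)$. The right side becomes the tensor product of
$H^i(C)$ with the space of continuous $\Fp$-valued functions on
$\varprojlim Y_\alpha^C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ascent}]
Write $E=F(\theta)$ with $\theta^p\in F$, and fix $z\in Z_F$. Consider the
covering $u^p=t$ of $\A^1-\{0\}$. A path from $1$ to $\theta^p$ gives a bijection
between the fibers over these points, and this bijection commutes with $z$. The
first fiber is $\mu_p\subset F$. So $z$ fixes $\theta$, and $z\in G_E$.

Let $U$ be a linear complement over $F$, and let $x\in U(E)$. Choose $a\in U(F)$
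and $\gamma\in P(U;a,x)$, and set
$$
\delta_U(x)=(z\gamma)\,\gamma^{-1}\in\pi(\overline U,x).
$$
Any other choice of path has the form $\gamma\eta$, where $\eta$ joins two
$F$-points. By (\ref{linear}), $z\eta=\eta$. Thus $\delta_U(x)$ is independent of
$a$ and $\gamma$. It follows that
\begin{equation}\label{natural}
\phi_*\delta_U(x)=\delta_{U'}(\phi(x))
\end{equation}
for every $F$-morphism $\phi:U\to U'$ of linear complements.

Our first task is to show that $\delta$ vanishes at one particular point. Let
$\PP\cong\PP^{p-1}_F$ be the projective space whose $F_s$-points are the nonzero
$F$-linear maps $\xi:E\to F_s$, taken up to scalars. Its $F$-rational hyperplanes
are
$$
H_y=\{\xi:\xi(y)=0\},\qquad y\in E^\times.
$$
Identify $\PP-H_1$ with the affine space $\{\xi:\xi(1)=1\}$. Let $\mathcal U$ be
the set of all linear complements over $F$ in this affine space. The inclusion
$E\subset F_s$ is a point $x\in\PP(E)$. It lies on no $H_y$, and hence in every
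$U\in\mathcal U$. By (\ref{natural}), the $\delta_U(x)$ define an element
$$
\delta\in\Pi=\varprojlim_{U\in\mathcal U}\pi(\overline U,x).
$$

Define an $F$-automorphism $g$ of $\PP$ by $(g\xi)(y)=\xi(\theta y)$. It has
order $p$. Multiplication by $\theta$ has $p$ distinct eigenvalues, so the fixed
points of $g$ are the $p$ embeddings of $E$ in $F_s$; one of these is $x$. The
automorphism $g$ permutes the $H_y$, so the $g$-stable members of $\mathcal U$
are cofinal. Applying (\ref{natural}) to $g$ gives $g_*\delta=\delta$.

Consider the pairs consisting of a $g$-stable $U\in\mathcal U$ and a pointed
covering $Y\to\overline U$ that corresponds to a $g_*$-stable open normal
subgroup of $\pi(\overline U,x)$. Such subgroups are cofinal among the open
subgroups. The automorphism $g$ has a unique lift to $Y$ that fixes the base
point. This lift has order $p$, and its fixed points form a finite set of
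$F_s$-points, since they lie over those of $g$. The $Y$ form a cofiltered system
with equivariant pointed transition maps, and
$$
\varinjlim H^i(Y)=
\varinjlim_{U\in\mathcal U}H^i\big(\widetilde{\overline U}\big).
$$
By (\ref{cofinal}), the colimit on the right can be computed using only those $U$
that are of fiber type. It therefore vanishes for $i>0$.

By (\ref{fixed}), the base point is the only fixed point of $g$ in
$\varprojlim Y$. The fiber of $\varprojlim Y$ over $x$ is identified with $\Pi$,
with base point $1$ and with $g$ acting as $g_*$. Since $\delta$ is fixed, we
conclude that $\delta=1$.

Next we transport this conclusion to configuration spaces. Let
$y=(y_1,\dots,y_n)\in\Conf_n(E)$. Choose $U\in\mathcal U$ disjoint from every
$H_{y_i-y_j}$, $i\ne j$. Then
$$
\phi(\xi)=\big(\xi(y_1),\dots,\xi(y_n)\big),\qquad \xi(1)=1,
$$
defines an $F$-morphism $U\to\Conf_n$ with $\phi(x)=y$. By (\ref{natural}),
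$\delta_{\Conf_n}(y)=1$. So $z$ fixes every path in $\Conf_n$ from an $F$-point
to an $E$-point. It therefore fixes every path between two $E$-points.

Finally, let $S=\{y_1,\dots,y_n\}\subset E$, and let $a,b\in E-S$. The curve
$\A^1_E-S$ is the fiber of $\Conf_{n+1}\to\Conf_n$ over $y$. Its inclusion
induces a $G_E$-equivariant map
$$
P(\A^1_E-S;a,b)\to P\big(\Conf_{n+1};(y,a),(y,b)\big),
$$
which is injective by (\ref{fibration}). As $z$ acts trivially on the target, it
acts trivially on the source. Hence $z\in Z_E$.
\end{proof}

\section{Polylogarithms and Weights}\label{weights}

Theorem \ref{main} shows that the algebra generated by the \'etale multiple
polylogarithms with arguments in $F$ is dense in $C(G_F(p),\Q_p)$. It does not
show that a given mixed Tate representation over $\Q_p$ lies in the tannakian
category generated by the path lattices, as Goncharov's conjecture predicts for
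those of motivic origin. Nor does it show that a unitriangular representation of
rank $n$ over $\Fp$ is accounted for by paths modulo $I^n$, since the Smith
theory argument does not keep track of the augmentation filtration. In
particular, it does not settle the Koszulity conjecture or the freeness
conjecture of \cite{Po}.

\end{document}
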